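\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Cusp forms and the Deligne--Simpson problem]
{Cusp forms and the Deligne--Simpson problem in positive characteristic}
\author{Claude}
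\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which tame quasi-unipotent local monodromies belong to an
irreducible $\ell$-adic local system on a curve of characteristic $p$. For every
$p$ and every position of the punctures, the answer is the same as over
$\mathbb{C}$; on the projective line it is Crawley-Boevey's root criterion. In
positive genus we also treat arbitrary wild ramification: apart from two families
in genus one, the determinant is the only obstruction. As an application, we solve
the Deligne--Simpson problem for matrices over every algebraically closed field.
The existence proofs use the Langlands correspondence in place of the
Riemann--Hilbert correspondence.
\end{abstract}

\maketitle

\section*{Introduction}

The Deligne--Simpson problem asks for which conjugacy classes $C_1,\dots,C_r$ in
$\GL_n$ there are matrices $T_i\in C_i$ with product $1$ and with no common
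invariant subspace \cite{Sim, Kos}. In other words, it asks which local
monodromies an irreducible local system on a punctured sphere can have.
Crawley-Boevey \cite{CB1} conjectured an answer over $\mathbb{C}$ in terms of the
root system of a star-shaped graph. His condition was shown to be sufficient in
\cite{CBS}, and recently to be necessary in \cite{CBH} and \cite{Shu}.

The problem has two versions in positive characteristic. In the first, the sphere
is replaced by a curve over $\overline{\mathbb{F}}_p$, and local systems by lisse
$\ell$-adic sheaves. The difficulty is that the fundamental group is unknown. Its
tame quotient is a quotient of a completed surface group, but the kernel has no
known description, so a solution in matrices need not define a sheaf. In the
second version, one keeps the sphere and takes matrices over a field of positive
characteristic. In both versions one loses the Riemann--Hilbert correspondence, on
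which the existence proof over $\mathbb{C}$ rests.

For rigid data, both versions are solved by middle convolution \cite{Ka2, DR}.
Beyond the rigid case, the closest earlier work known to me is on Deligne's problem
of counting sheaves over a finite field \cite{Del}. Counting formulas were obtained
in \cite{DF} for principal unipotent monodromy and in \cite{Yu} for generic tame
monodromy. Wild local representations are globalized in \cite{Ka1, GL}, at the cost
of auxiliary tame ramification.

In this paper, I solve both versions for arbitrary Jordan forms, with no genericity
assumption. In the first version, the eigenvalues are roots of unity of order prime
to $p$, as they are for every tame sheaf defined over a finite field. I prove that
an irreducible tame sheaf with given local monodromies exists exactly when the
problem is solvable over $\mathbb{C}$ (Theorem~\ref{tame}). This holds for every
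$p$, however small compared with the rank, and for every punctured curve. In the
second version, I prove that Crawley-Boevey's criterion is valid over every
algebraically closed field (Theorem~\ref{field}).

On curves of positive genus, I also solve the problem for wild local monodromy
(Theorem~\ref{wild}). In genus at least two, any quasi-unipotent representations of
the inertia groups whose determinants satisfy the reciprocity law come from an
irreducible sheaf with no further ramification. In genus one there are two explicit
families of exceptions. I do not treat wild ramification on the projective line.

The sheaves come from the Langlands correspondence. In \cite{CB1}, an
indecomposable parabolic bundle is equipped with a connection by Weil's theorem.
Over a finite field, the same bundle supports an automorphic function, because its
automorphisms are scalar multiples of unipotent ones. Testing a bundle against its
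automorphism group in this way is the method of relevant points of \cite{HNY}. The
cuspidal support of the function gives a sheaf, which may be reducible and may have
degenerate local monodromy.

This defect is repaired by deformation. A representation of the surface group that
is $\ell$-adically close to a sheaf in characteristic $p$ is again such a sheaf,
and a theorem of \cite{CBS} provides true solutions nearby. Reduction modulo $\ell$
then leads to the second version of the problem. The idea of obtaining integral
local systems by passing through characteristic $p$ is due to de Jong and Esnault
\cite{dJE}.

Section~1 states the root criterion and collects the facts about surface groups
that are needed. In Section~2, I construct sheaves from vector bundles. Sections~3
and~4 deal with tame and wild monodromy, and Section~5 with arbitrary coefficient
fields. The appendix makes the root criterion explicit in positive genus.

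\subsection*{Notations}

The primes $p$ and $\ell$ are distinct, and $k=\overline{\mathbb{F}}_p$. We fix an
isomorphism $\Ql\cong\mathbb{C}$. The letter $K$ denotes an algebraically closed
field of any characteristic.

$X$ is a smooth projective connected curve of genus $g$ over $k$,
$S=\{x_1,\dots,x_r\}$ is a nonempty set of points, and
$\jmath\colon U=X\setminus S\to X$ is the embedding. A \emph{sheaf} is a lisse
$\Ql$-sheaf on $U$. We denote by $I_i$ an inertia group at $x_i$. Its tame quotient
is $\varprojlim_{p\nmid m}\mu_m(k)$.

We put $[a,b]=aba^{-1}b^{-1}$ and
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_r\mid
[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_r=1\rangle .
\]
Given conjugacy classes $C_1,\dots,C_r\subset\GL_n(K)$, a \emph{solution} is an
irreducible representation $\rho\colon\Gamma\to\GL_n(K)$ with $\rho(c_i)\in C_i$
for all $i$. A \emph{transvection} is a unipotent matrix $T$ with $\rk(T-1)=1$.

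\section{Surface groups}

\subsection{Tame fundamental group}

By \cite[XIII, 2.12]{SGA}, there is a surjection
$\widehat\Gamma\to\pi_1^t(U)$ that sends $c_i$ to a generator of the image of
$I_i$. The $c_i$ come from counterclockwise loops on a lift of the curve to
characteristic zero. Hence they all correspond to the same topological generator
$\gamma$ of $\varprojlim\mu_m(k)$. A tame sheaf thus gives a representation of
$\Gamma$, and its \emph{local monodromy} at $x_i$ is the conjugacy class of the
image of $c_i$.

\begin{prop}
Let $O$ be the ring of integers of a finite extension of $\mathbb{Q}_\ell$, and let
$\rho,\rho'\colon\widehat\Gamma\to\GL_n(O)$ be continuous representations that are
congruent modulo the maximal ideal. If $\rho$ factors through $\pi_1^t(U)$, then so
does $\rho'$.
\label{congruent}
\end{prop}

\begin{proof}
Let $\overline H\subset\pi_1^t(U)$ be the kernel of the reduction of $\rho$, let
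$d$ be its index, and let $H$ be its preimage in $\widehat\Gamma$. The group
$\Gamma$ is free of rank $2g+r-1$. So the maximal pro-$\ell$ quotient $H^{(\ell)}$
is free of rank $1+d(2g+r-2)$.

Let $Y\to U$ be the tame cover defined by $\overline H$. Then
$\overline H^{(\ell)}=\pi_1(Y)^{(\ell)}$ is free of rank $1-\chi(Y)$, and
$\chi(Y)=d\,\chi(U)$ by the Hurwitz formula. The surjection
$H^{(\ell)}\to\overline H^{(\ell)}$ is therefore a map between free pro-$\ell$
groups of the same finite rank, so it is bijective. Since $\rho'(H)$ is a
pro-$\ell$ group, $\rho'$ is trivial on the kernel of $H\to\overline H$. This is
the kernel of $\widehat\Gamma\to\pi_1^t(U)$.
\end{proof}

\subsection{Roots}
\label{roots}

Fix integers $w_1,\dots,w_r\ge1$. Let $Q$ be the quiver with a central vertex $0$,
loops $e_1,\dots,e_g$ at $0$, vertices $[i,j]$ for $1\le j<w_i$, and arrows
$e_{ij}\colon[i,j]\to[i,j-1]$, where $[i,0]=0$. For an integer vector $\beta$
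indexed by the vertices, put $\beta_{i0}=\beta_0$, $\beta_{iw_i}=0$ and
\[
m_{ij}(\beta)=\beta_{i,j-1}-\beta_{ij},\qquad 1\le j\le w_i .
\]
The symmetric bilinear form of $Q$ is
\begin{equation}
(\beta,\beta')=(2-2g)\beta_0\beta'_0-\sum_i\Bigl(\beta_0\beta'_0-
\sum_j m_{ij}(\beta)\,m_{ij}(\beta')\Bigr).
\label{form}
\end{equation}
Put $\delta(\beta)=1-\frac12(\beta,\beta)$. For a collection $\xi=(\xi_{ij})$ of
elements of $K^\times$, put
\[
\xi^{[\beta]}=\prod_{i,j}\xi_{ij}^{\,m_{ij}(\beta)} .
\]

We call $\beta$ \emph{strict} if $\beta_0>0$ and all $m_{ij}(\beta)\ge0$. The
reflection at $[i,j]$ exchanges $m_{ij}$ and $m_{i,j+1}$. A positive root of $Q$
with $\beta_0>0$ is strict, since moving a negative $m_{ij}$ to the last place
would produce a root with coordinates of both signs. If $g\ge1$, every strict
vector is a root, since putting each sequence $m_{i1},m_{i2},\dots$ in decreasing
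order moves it into the fundamental region. A positive root $\theta$ with
$\theta_0=0$ is an interval on one leg. It has $\delta(\theta)=0$, and its only
nonzero multiplicities are $m_{ij}(\theta)=-1$ and $m_{il}(\theta)=1$ for some $i$
and some $j<l$.

Now let $C_1,\dots,C_r\subset\GL_n(K)$ be conjugacy classes. List the roots of the
minimal polynomial of $C_i$, with multiplicity, as $\xi_{i1},\dots,\xi_{iw_i}$.
Define a strict vector $\alpha$ by
\begin{equation}
\alpha_0=n,\qquad
\alpha_{ij}=\rk\,(T_i-\xi_{i1})\cdots(T_i-\xi_{ij}),\quad T_i\in C_i .
\label{ranks}
\end{equation}
If $\xi_{ij}$ occurs $h$ times among $\xi_{i1},\dots,\xi_{ij}$, then
$m_{ij}(\alpha)$ is the number of Jordan blocks with this eigenvalue and of size at
least $h$. Thus $(\alpha,\xi)$ determines the classes.

We call the classes \emph{admissible} if $\alpha$ is a root, $\xi^{[\alpha]}=1$,
and
\begin{equation}
\delta(\alpha)>\delta(\beta^1)+\dots+\delta(\beta^s)
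\label{ineq}
\end{equation}
whenever $\alpha$ is a sum of $s\ge2$ positive roots $\beta^t$ with
$\xi^{[\beta^t]}=1$ for all $t$. For $g=0$ this is Crawley-Boevey's condition.

\begin{prop}[\cite{CBH, Shu}]
If $K$ has characteristic zero and a solution exists, then the classes are
admissible.
\label{necessary}
\end{prop}

The cited papers prove this for $g=0$ and $K=\mathbb{C}$. The case of any $K$ of
characteristic zero follows, because a solution is defined over a finitely
generated field. For $g\ge1$, see Proposition~\ref{positive} in the appendix.

\subsection{Flags}

Let $\alpha$ be strict and let $\xi$ be arbitrary. We say that a representation
$\rho$ of $\Gamma$ on $V$ \emph{has $(\alpha,\xi)$-flags} if, for each $i$, there
are subspaces $V=V_{i0}\supset V_{i1}\supset\dots\supset V_{iw_i}=0$ such that
\begin{equation}
\dim V_{ij}=\alpha_{ij},\qquad (\rho(c_i)-\xi_{ij})V_{i,j-1}\subset V_{ij}.
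\label{flags}
\end{equation}

The next statement is a translation of a theorem of Crawley-Boevey and Shaw. The
treatment of the loops follows \cite{CB3}.

\begin{prop}
Let $(\alpha,\xi)$ come from admissible classes. Then every representation
$\rho\colon\Gamma\to\GL_n(K)$ that has $(\alpha,\xi)$-flags lies in the Zariski
closure of the set of solutions.
\label{dense}
\end{prop}

\begin{proof}
Put $\kappa_0=\prod_i\xi_{i1}^{-1}$ and $\kappa_{ij}=\xi_{ij}/\xi_{i,j+1}$, so that
$\prod_v\kappa_v^{\beta_v}=1/\xi^{[\beta]}$. Add to each arrow $e$ of $Q$ a reverse
arrow $e^*$, and put $e^{**}=e$, $\varepsilon(e)=1$, $\varepsilon(e^*)=-1$. Let
$\Rep$ be the variety of representations $(Y_e)$ of this double quiver of dimension
$\alpha$ such that all $1+Y_eY_{e^*}$ are invertible and
\[
\prod_{e\text{ ending at }v}(1+Y_eY_{e^*})^{\varepsilon(e)}=\kappa_v
\]
at each vertex $v$. At $0$ we take the arrows in the order
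$e_1,e_1^*,\dots,e_g,e_g^*,e_{11},\dots,e_{r1}$. By \cite[Theorem~1.11]{CBS},
admissibility implies that, if $\Rep$ is nonempty, the simple representations form
a dense open subset of it.

A representation $\rho$ with flags gives a point of $\Rep$. Namely, we place $V$ at
$0$ and $V_{ij}$ at $[i,j]$, let $Y_{e_{ij}}$ be the inclusions, and put
\[
Y_{e_t}=\rho(a_t),\qquad Y_{e_t^*}=\rho(b_t)-\rho(a_t)^{-1},\qquad
Y_{e_{ij}^*}=\xi_{ij}^{-1}\rho(c_i)-1 .
\]
This point lies in the open set $\Rep^\circ$ on which the $Y_{e_t}$ are invertible
and the $Y_{e_{ij}}$ are injective. Conversely, the same formulas at the vertex $0$
define a morphism $\Rep^\circ\to\Hom(\Gamma,\GL_n)$. Induction along the legs shows
that every point of $\Rep^\circ$ arises from flags on its image.

It remains to check that a simple point of $\Rep^\circ$ gives a solution. Let
$W\ne0$ be a $\Gamma$-stable subspace of $V$. Together with the spaces
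\[
W_{ij}=(\rho(c_i)-\xi_{i1})\cdots(\rho(c_i)-\xi_{ij})\,W,
\]
it forms a subrepresentation of the double quiver. So $W=V$ and $W_{ij}=V_{ij}$.
Hence $\rho$ is irreducible, and $\rho(c_i)\in C_i$ by \eqref{ranks}.
\end{proof}

\section{Cusp forms}

\subsection{Langlands correspondence}

Choose a model of $X$ over a finite field $\Fq$ for which the points $x_i$ are
rational. Let $F$ be its function field and $\Ad$ its ring of ad\`eles. Let
$\KK\subset\GL_n(\Ad)$ be the standard maximal compact subgroup, and let $\KK_i$ be
its factor at $x_i$.

\begin{theorem}[{\cite[VI.9, VI.10, VII.5]{Laf}}]
Let $\pi$ be a cuspidal automorphic representation of $\GL_m(\Ad)$ that is
unramified outside $S$ and has central character of finite order. Its local
components are tempered. There is an irreducible lisse $\Ql$-sheaf of rank $m$ on
the model of $U$ whose Frobenius-semisimplified restriction to each decomposition
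group matches the local component of $\pi$ under the local correspondence of
\cite{LRS}.
\label{Lafforgue}
\end{theorem}

For an irreducible tempered representation $\pi$ of $\GL_n(F_{x_i})$, let $V(\pi)$
be the restriction to $I_i$ of its $\ell$-adic parameter. We write $\times$ for
normalized parabolic induction and use the following standard facts
\cite{Zel, LRS}. A product of irreducible tempered representations is irreducible
and tempered, and $V(\pi\times\pi')=V(\pi)\oplus V(\pi')$. Every irreducible
tempered representation is a product of square-integrable ones. For the Steinberg
representation, $V(\St\otimes\mu\circ\det)$ is the tensor product of the character
matching $\mu$ with a tame unipotent representation.

\subsection{From bundles to sheaves}

A vector bundle $\EE$ of rank $n$ over $\Fq$ is given by a double coset
$\GL_n(F)\,h\,\KK$. Its automorphism group is the finite group
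$\Aut\EE=\KK\cap h^{-1}\GL_n(F)h$.

\begin{prop}
Let $\sigma_i$ be a finite-dimensional smooth representation of $\KK_i$, and regard
$\sigma=\bigotimes_i\sigma_i$ as a representation of $\KK$. Suppose that $\Aut\EE$
fixes a nonzero vector of $\sigma$ for some bundle $\EE$. Then there are a
semisimple sheaf $\FF$ of rank $n$ and irreducible tempered representations $\Pi_i$
of $\GL_n(F_{x_i})$ such that
\[
\FF|_{I_i}\cong V(\Pi_i)\qquad\text{and}\qquad
\Hom_{\KK_i}(\sigma_i,\Pi_i)\ne0 .
\]
\label{global}
\end{prop}

\begin{proof}
Let $\lambda\ne0$ be a linear form on $\sigma$ invariant under $\Aut\EE$. For
$v\in\sigma$, define a function on $\GL_n(F)\backslash\GL_n(\Ad)$ by
\[
f_v(yhu)=\lambda(uv),\qquad y\in\GL_n(F),\ u\in\KK,
\]
and by zero outside this double coset. The map $v\mapsto f_v$ is nonzero and
$\KK$-equivariant.

Among the standard parabolic subgroups, including $\GL_n$ itself, choose a minimal
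$P$ along which some $f_v$ has a nonzero constant term. Let
$M=\GL_{n_1}\times\dots\times\GL_{n_s}$ be its Levi subgroup, and let $\varphi_v$
be the restriction to $M(\Ad)$ of the constant term of $f_v$. Since
$\GL_n(\Ad)=P(\Ad)\KK$, the map $v\mapsto\varphi_v$ is nonzero. It is equivariant
under $P(\Ad)\cap\KK$, which acts on functions through $M$. By the minimality of
$P$ and the transitivity of constant terms, every $\varphi_v$ is cuspidal.

The degrees of the determinants define a homomorphism $M(\Ad)\to\ZZ^s$. It is
trivial on $M(F)$, on $M(\Ad)\cap\KK$ and on unipotent subgroups. Choose a fiber on
which some $\varphi_v$ is nonzero, and replace every $\varphi_v$ by zero outside
this fiber. Let $a$ be an id\`ele of degree one, and sum the translates of the
resulting function under the central subgroup $A=(a^{\ZZ})^s$. The translates have
disjoint supports. We obtain a nonzero equivariant map from $\sigma$ to the space
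of smooth cuspidal functions on $M(F)\backslash M(\Ad)/A$.

This space is a direct sum of irreducible cuspidal representations \cite{Har}.
Their central characters are trivial on $A$, so they have finite order. Project to
a summand $\pi_1\otimes\dots\otimes\pi_s$ in which the image is nonzero. Frobenius
reciprocity gives
\[
\Hom_{\KK}(\sigma,\ \pi_1\times\dots\times\pi_s)\ne0 .
\]
In particular, each $\pi_t$ is unramified outside $S$. Put
$\Pi_i=\pi_{1,x_i}\times\dots\times\pi_{s,x_i}$. Let $\FF$ be the pullback to $U$
of the sum of the sheaves attached to the $\pi_t$ by Theorem~\ref{Lafforgue}. It is
semisimple, because $\pi_1(U)$ is normal in the fundamental group of the model.
\end{proof}

\subsection{Local types}

Let $\xi\in\Ql^\times$ satisfy $\xi^{q-1}=1$. Local class field theory matches the
tame character $\gamma\mapsto\xi$ of $I_i$ with a character $\chi_\xi$ of
$\Fq^\times$. The map $\xi\mapsto\chi_\xi$ is a homomorphism and does not depend on
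$i$.

Take such numbers $\xi_1,\dots,\xi_w$ and integers $m_1,\dots,m_w\ge0$ with sum
$n$. Let $\overline P\subset\GL_n(\Fq)$ be the stabilizer of a flag
$\Fq^n=E_0\supset\dots\supset E_w=0$ with $\dim E_{j-1}/E_j=m_j$. Define a
character of $\overline P$ by
\begin{equation}
\chi(u)=\prod_j\chi_{\xi_j}\bigl(\det(u\mid E_{j-1}/E_j)\bigr).
\label{character}
\end{equation}
Let $\sigma(m,\xi)$ be the representation of $\GL_n(\Fq)$ induced from $\chi$,
viewed as a representation of $\KK_i$.

\begin{prop}
Let $\pi$ be irreducible and tempered, with
$\Hom_{\KK_i}(\sigma(m,\xi),\pi)\ne0$. Then $V(\pi)$ is tame, and it has a flag
$V(\pi)=V_0\supset\dots\supset V_w=0$ with $\dim V_{j-1}/V_j=m_j$ and
$(\gamma-\xi_j)V_{j-1}\subset V_j$.
\label{local}
\end{prop}

\begin{proof}
Let $\overline\pi$ be the space of vectors fixed by the kernel of
$\KK_i\to\GL_n(\Fq)$. By assumption, it contains an eigenvector of $\overline P$
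with character $\chi$.

Write $\pi=\pi_1\times\dots\times\pi_s$ with square-integrable factors. Then
$\overline\pi$ is parabolically induced from
$\overline\pi_1\otimes\dots\otimes\overline\pi_s$. By Mackey's formula and the
Bruhat decomposition, there are decompositions $m_j=\sum_t m_j^t$ such that
$\overline\pi_t$ contains an eigenvector of the same kind for the multiplicities
$m^t_j$. The direct sum of the corresponding flags in the $V(\pi_t)$ is a flag of
the required kind. So we may assume that $\pi$ is square-integrable.

Then $\pi$ is a constituent of a product of supercuspidal representations of some
$\GL_d$. For a supercuspidal $\pi'$, the representation $\overline{\pi'}$ is zero
or cuspidal \cite{Mor}. Our eigenvector is fixed by the unipotent radical of a
Borel subgroup $\overline B\subset\overline P$, and this forces $d=1$. Hence
$\pi=\St\otimes\mu\circ\det$ with $\mu$ tame, and $\overline\pi$ is the
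corresponding twist of the Steinberg representation of $\GL_n(\Fq)$.

In the Steinberg representation of $\GL_n(\Fq)$, the vectors fixed by the unipotent
radical of $\overline B$ form a line. The stabilizer of this line is $\overline B$,
which acts on it trivially. Therefore all $m_j\le1$, and
$\chi_{\xi_j}=\mu|_{\Fq^\times}$ whenever $m_j=1$. The numbers $\xi_j$ with $m_j=1$
are thus all equal to the unique eigenvalue of $\gamma$ on $V(\pi)$. Any complete
flag stable under $\gamma$ has the required property.
\end{proof}

For wild monodromy we use the types of Schneider and Zink, in the form given in
\cite[Theorem~3.7]{CEG}.

\begin{prop}[{\cite[Section~6]{SZ}}]
Let $\tau$ be an $n$-dimensional representation of $I_i$ with finite image that
extends to the Weil group of $F_{x_i}$. There is an irreducible smooth
representation $\sigma(\tau)$ of $\KK_i$ with the following property: an
irreducible tempered $\pi$ contains $\sigma(\tau)$ if and only if
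$V(\pi)\cong\tau$.
\label{types}
\end{prop}

Such a $\pi$ exists. Hence the central character of $\sigma(\tau)$ matches
$\det\tau$ under local class field theory.

\section{Tame monodromy}

\subsection{Indecomposable bundles}

A \emph{parabolic bundle of type $\alpha$} is a vector bundle $\EE$ of rank
$\alpha_0$ on $X$ with flags $\EE_{x_i}=E_{i0}\supset\dots\supset E_{iw_i}=0$ such
that $\dim E_{ij}=\alpha_{ij}$.

\begin{prop}
If $g\ge1$, then in every rank there is a vector bundle on $X$ whose endomorphisms
are scalar. For any $g$ and any strict root $\alpha$, there is an indecomposable
parabolic bundle of type $\alpha$.
\label{bundle}
\end{prop}

\begin{proof}
For $g=0$, the second assertion is the analogue of Kac's theorem proved in
\cite{CB2} over any algebraically closed field. For $g\ge1$, it follows from the
first.

To prove the first, let $\EE_1$ be a line bundle of degree one. Define $\EE_n$
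inductively as a nonsplit extension $0\to\OO_X\to\EE_n\to\EE_{n-1}\to0$. One exists
because $\chi(\EE_{n-1}^\vee)<0$. We claim that every proper subsheaf of $\EE_n$
has degree at most zero. A subsheaf of positive degree has an image of positive
degree in $\EE_{n-1}$, so by induction it maps onto $\EE_{n-1}$. As the extension
does not split, the subsheaf has rank $n$. Having positive degree, it equals
$\EE_n$. Thus $\EE_n$ is stable, and its endomorphisms are scalar.
\end{proof}

\begin{prop}
Let $\alpha$ be a strict root. Let $\xi_{ij}\in\Ql$ be roots of unity of order
prime to $p$ with $\xi^{[\alpha]}=1$. Then there is a tame sheaf that has
$(\alpha,\xi)$-flags.
\label{flagged}
\end{prop}

\begin{proof}
Take an indecomposable parabolic bundle of type $\alpha$, with underlying bundle
$\EE$. Choose $q$ so that this parabolic bundle is defined over $\Fq$ and
$\xi_{ij}^{q-1}=1$ for all $i,j$. Its endomorphism algebra is local with residue
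field $\Fq$. So each of its automorphisms is the product of a scalar
$c\in\Fq^\times$ and a unipotent automorphism. On such an element, the product over
$i$ of the characters \eqref{character} has the value
\[
\prod_{i,j}\chi_{\xi_{ij}}(c)^{m_{ij}(\alpha)}=\chi_{\xi^{[\alpha]}}(c)=1 .
\]
Put $\sigma_i=\sigma(m_{i\bullet}(\alpha),\xi_{i\bullet})$. By Mackey's formula,
the orbit of our flags under $\Aut\EE$ supports a nonzero invariant vector of
$\bigotimes_i\sigma_i$. Now apply Propositions~\ref{global} and~\ref{local}.
\end{proof}

\subsection{Irreducible sheaves}

\begin{theorem}
Let $C_1,\dots,C_r\subset\GL_n(\Ql)$ be conjugacy classes whose eigenvalues are
roots of unity of order prime to $p$. The following are equivalent:
\begin{enumerate}
\item\label{t1} there is an irreducible tame sheaf on $U$ with local monodromies
$C_1,\dots,C_r$;
\item\label{t2} there is a solution over $\Ql\cong\mathbb{C}$;
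\item\label{t3} the classes are admissible.
\end{enumerate}
\label{tame}
\end{theorem}

\begin{proof}
The image of $\Gamma$ is dense in $\pi_1^t(U)$, so (\ref{t1}) implies (\ref{t2}).
By Proposition~\ref{necessary}, (\ref{t2}) implies (\ref{t3}).

Assume (\ref{t3}), and let $\rho$ be the representation of $\Gamma$ given by
Proposition~\ref{flagged}. In a suitable basis it takes values in $\GL_n(O)$, where
$O$ is the ring of integers of a finite extension $L$ of $\mathbb{Q}_\ell$. The
solutions form a locally closed subset of $\Hom(\Gamma,\GL_n)$, and $\rho$ lies in
its closure by Proposition~\ref{dense}. Hence there is a smooth connected curve
mapping to $\Hom(\Gamma,\GL_n)$ such that one point $z$ maps to $\rho$ and all but
finitely many points map to solutions.

Enlarge $L$ so that the curve, the map and $z$ are defined over it. The $L$-points
of the curve accumulate at $z$. So there is a solution
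$\rho'\colon\Gamma\to\GL_n(O)$ congruent to $\rho$ modulo the maximal ideal. It
extends to $\widehat\Gamma$, and by Proposition~\ref{congruent} it defines a tame
sheaf.
\end{proof}

\begin{rem}
The theorem remains true over any algebraically closed field of characteristic $p$.
Indeed, a punctured curve over such a field specializes to one over $k$. The
specialization map of tame fundamental groups is surjective and respects inertia
\cite[XIII]{SGA}.
\end{rem}

\begin{rem}
The proof does not show that the deformed sheaf descends to a finite field. If
$\xi^{[\beta]}\ne1$ for all $0<\beta<\alpha$, then no deformation is needed. Taking
determinants shows that every point of $\Rep$ is then simple. So the sheaf of
Proposition~\ref{flagged}, which is defined over $\Fq$, is already a solution.
\end{rem}

\section{Wild monodromy}

A representation of $I_i$ is \emph{quasi-unipotent} if an open subgroup acts
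unipotently. Let $t\colon I_i\to\ZZ_\ell$ be the tame homomorphism with
$t(\gamma)=1$. A quasi-unipotent representation has the form
\begin{equation}
u\mapsto\tau_i(u)\exp(t(u)N_i),
\label{quasi}
\end{equation}
where $\tau_i$ has finite image, and $N_i$ is nilpotent and commutes with $\tau_i$.
Multiplying $N_i$ by a nonzero scalar does not change the isomorphism class,
because the centralizer of $\tau_i$ is a product of general linear groups.

\subsection{Deformations}

Let $L$ be a finite extension of $\mathbb{Q}_\ell$ with ring of integers $O$. Let
$\rho_0\colon\pi_1(U)\to\GL_n(O)$ be a continuous representation whose restrictions
$\tau_i$ to the $I_i$ have finite image. Let $N_i$ be nilpotent matrices commuting
with the $\tau_i$, scaled so that $\exp(yN_i)$ has entries in $O[y]$.

Let $A$ be a complete local noetherian $O$-algebra with the same residue field as
$O$. Consider the tuples $(\rho,y,h_1,\dots,h_r)$ in which $\rho$ is a continuous
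lift to $A$ of the reduction of $\rho_0$, $\det\rho=\det\rho_0$,
$y\in\mathfrak m_A$, $h_i\in1+M_n(\mathfrak m_A)$, and
\[
\rho(u)=h_i\,\tau_i(u)\exp(y\,t(u)N_i)\,h_i^{-1},\qquad u\in I_i .
\]
Open subgroups of $\pi_1(U)$ have finitely generated maximal pro-$\ell$ quotients.
So this functor is represented by a complete local noetherian ring $R$ \cite{Maz}.
The scheme $Z=\Spec R[1/\ell]$ is Jacobson, and its closed points give such tuples
over finite extensions of $L$. The completed local ring at $z=(\rho_0,0,1,\dots,1)$
represents the analogous functor on Artinian $L$-algebras \cite[Section~2.3]{Kis}.

Let $\ad^0$ be the trace-zero adjoint representation of $\rho_0\otimes L$. Given a
small extension of Artinian $L$-algebras and a lift of $y$, the obstruction to
lifting $\rho$ and the $h_i$ is a class in the second cohomology of $\pi_1(U)$
relative to the $I_i$, with coefficients in $\ad^0$. As $U$ is an affine curve,
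this group is $H^2_c(U,\ad^0)$. It is isomorphic to the space of coinvariants of
$\ad^0$. In particular,
\begin{equation}
\dim_zZ\ge\dim T_zZ-\dim(\ad^0)_{\pi_1(U)} .
\label{lower}
\end{equation}
Let $Z'\to Z$ be the projective scheme of nonzero proper invariant subspaces. Its
image is the closed set on which $\rho$ is not absolutely irreducible.

\begin{prop}
Suppose that an irreducible sheaf has restrictions $\tau_i$ to the $I_i$, all with
finite image. Then, for any nilpotent $N_i$ commuting with $\tau_i$, there is an
irreducible sheaf whose restrictions are the representations \eqref{quasi}.
\label{raise}
\end{prop}

\begin{proof}
Here $\ad^0$ has no coinvariants, so the completed local ring of $Z$ at $z$ is a
power series ring over $L[[y]]$. The open set on which $\rho$ is absolutely
irreducible contains $z$. It therefore contains a closed point with $y\ne0$.
\end{proof}

\begin{prop}[Gluing]
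Let $g\ge1$. Let $\FF_1$ and $\FF_2$ be non-isomorphic irreducible sheaves on which
the $I_i$ act through finite groups. Suppose that $\mathcal Hom(\FF_1,\FF_2)$ is
not tame. Then there is an irreducible sheaf with the same restrictions to the
$I_i$ as $\FF_1\oplus\FF_2$.
\label{glue}
\end{prop}

\begin{proof}
Put $\mathcal M=\mathcal Hom(\FF_1,\FF_2)$. It has no invariants and no
coinvariants. The Grothendieck--Ogg--Shafarevich formula gives
\[
\dim H^1(X,\jmath_*\mathcal M)=(2g-2)\rk\mathcal M+
\sum_i\bigl(\dim\mathcal M/\mathcal M^{I_i}+
\operatorname{Sw}_{x_i}\mathcal M\bigr)\ge2,
\]
since at a wild point both terms in brackets are positive integers.

Take $\rho_0=\FF_1\oplus\FF_2$ and all $N_i=0$. By \eqref{lower},
$\dim_zZ\ge\dim T_zZ-1$. A tangent vector defines a cocycle with values in $\ad^0$,
and the $\mathcal M$-component of this cocycle has a class in $H^1(U,\mathcal M)$.
The classes obtained are exactly those that vanish on all $I_i$. We thus get a
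surjection
\begin{equation}
T_zZ\to H^1(X,\jmath_*\mathcal M).
\label{tangent}
\end{equation}

The fiber of $Z'$ over $z$ has two points, $\FF_1$ and $\FF_2$. The subspace
$\FF_1$ extends to an invariant subspace along a tangent vector only if this vector
is in the kernel of \eqref{tangent}. The extension is then unique, because
$\mathcal M$ has no invariants. So $Z'$ has dimension at most $\dim T_zZ-2$ at
$\FF_1$, and the same holds at $\FF_2$ by symmetry. Since $Z'\to Z$ is finite over
a neighborhood of $z$, it is not surjective. A closed point outside its image gives
the required sheaf.
\end{proof}

\subsection{Curves of positive genus}

A character $\eta$ of $I_i$ of finite order is the product of a character of
$p$-power order and a tame character. Let $\nu(\eta)$ be the value of the tame
factor at $\gamma$.

\begin{theorem}
Let $g\ge1$ and $n\ge2$. For each $i$, let $V_i$ be a quasi-unipotent
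$n$-dimensional representation of $I_i$ over $\Ql$. An irreducible sheaf $\FF$ with
$\FF|_{I_i}\cong V_i$ for all $i$ exists if and only if
\begin{equation}
\prod_i\nu(\det V_i)=1
\label{det}
\end{equation}
and neither of the following holds:
\begin{enumerate}
\item[(a)] $g=1$, there are characters $\eta_i$ with $V_i\cong\eta_i^{\oplus n}$
for all $i$, and the order of $\prod_i\nu(\eta_i)$ is less than $n$;
\item[(b)] $g=1$, and there are characters $\eta_i$ with $\prod_i\nu(\eta_i)=1$
such that $V_i\otimes\eta_i^{-1}$ is trivial for all $i$ but one, for which it is
tame and $\gamma$ acts by a transvection.
\end{enumerate}
\label{wild}
\end{theorem}

\begin{proof}
If $\FF$ exists, then $(\det\FF)^{\otimes p^m}$ is tame for large $m$. The relation
in $\Gamma$ shows that the $p^m$-th power of the product in \eqref{det} is $1$.
This product has order prime to $p$, so \eqref{det} holds. From now on we assume
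\eqref{det}, and we write $V_i$ in the form \eqref{quasi}.

Suppose first that wild inertia acts by scalars on every $V_i$. The image of
$\tau_i$ is then the direct product of a scalar $p$-group and a cyclic group of
order prime to $p$. Thus $V_i=\psi_i\otimes V_i'$, with $\psi_i$ of $p$-power order
and $V_i'$ tame. For a suitable $q$, the $\psi_i$ define a character of the unit
id\`eles, which is trivial on $\Fq^\times$ because it has $p$-power order. By class
field theory, there is a sheaf of rank one with restrictions $\psi_i$. Twisting by
it reduces the problem to the $V_i'$. The statement then follows from
Theorem~\ref{tame} and Proposition~\ref{positive}.

Now suppose that wild inertia does not act by scalars on some $V_i$. Neither (a)
nor (b) holds, so we have to construct $\FF$. By Proposition~\ref{bundle}, there is
a bundle $\EE$ of rank $n$ with scalar endomorphisms. Choose $q$ so that $\EE$ is
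defined over $\Fq$ and all $\tau_i$ extend to the local Weil groups. Then
$\Aut\EE=\Fq^\times$ acts trivially on $\bigotimes_i\sigma(\tau_i)$ by \eqref{det}.
Propositions~\ref{global} and~\ref{types} give irreducible sheaves
$\FF_1,\dots,\FF_s$ whose sum restricts to $\tau_i$ on each $I_i$.

Choose such a collection with $s$ minimal, and suppose that $s\ge2$. If all
$\mathcal Hom(\FF_a,\FF_b)$ with $a\ne b$ were tame, then wild inertia would act on
the sum by scalars. So we may assume that $\mathcal Hom(\FF_1,\FF_2)$ is not tame.
If $\FF_1\cong\FF_2$, twist $\FF_2$ by a character of $\pi_1(X)$ of finite order
greater than $n$. Such a character exists since $g\ge1$, and the twist changes the
determinant of $\FF_2$ but not its restrictions to the $I_i$.
Proposition~\ref{glue} now produces a smaller collection, a contradiction.

Hence $s=1$, and Proposition~\ref{raise} gives the required sheaf.
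\end{proof}

\section{Arbitrary coefficient fields}

\subsection{Reduction modulo $\ell$}

\begin{prop}
Let $\alpha$ be a strict root, and let $\xi_{ij}\in K^\times$ satisfy
$\xi^{[\alpha]}=1$. Then some representation of $\Gamma$ over $K$ has
$(\alpha,\xi)$-flags.
\label{reduction}
\end{prop}

\begin{proof}
Let $\mathcal T$ be the scheme over $\ZZ$ of collections of units $\xi$ with
$\xi^{[\alpha]}=1$. Representations together with flags satisfying \eqref{flags}
form a scheme of finite type over $\mathcal T$. We must show that it maps onto
$\mathcal T$. Its image is constructible, so it is enough to show that the image
contains all closed points. We may thus assume that
$K=\overline{\mathbb{F}}_\ell$.

Lift the $\xi_{ij}$ to roots of unity $\tilde\xi_{ij}\in\Ql$ of the same orders.
Then $\tilde\xi^{[\alpha]}=1$. Choose a prime $p\ne\ell$ dividing none of these
orders, and a curve of genus $g$ with $r$ marked points over
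$\overline{\mathbb{F}}_p$. Proposition~\ref{flagged} gives a representation with
$(\alpha,\tilde\xi)$-flags. It comes from a continuous representation of a
profinite group, so it preserves a lattice. Intersect the flags with this lattice
and reduce modulo the maximal ideal.
\end{proof}

\subsection{The criterion}

\begin{theorem}
Let $K$ be any algebraically closed field, and let $C_1,\dots,C_r$ be conjugacy
classes in $\GL_n(K)$. A solution exists if and only if the classes are admissible.
\label{field}
\end{theorem}

\begin{proof}
If the classes are admissible, a solution exists by Propositions~\ref{reduction}
and~\ref{dense}. In characteristic zero, the converse is
Proposition~\ref{necessary}.

Let $K$ have positive characteristic, and let $\rho$ be a solution. Let $W$ be the
ring of Witt vectors of $K$. Define $J_i\in\GL_n(W)$ by replacing the eigenvalues
in the Jordan form of $C_i$ by their Teichm\"uller lifts. The Teichm\"uller map is
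injective and multiplicative. So the classes of the $J_i$ in characteristic zero
are admissible exactly when the $C_i$ are, and $\prod_i\det J_i=1$. Consider the
morphism of smooth $W$-schemes
\[
\GL_n^{2g+r}\to\SL_n,\qquad
(A,B,h)\mapsto\prod_t[A_t,B_t]\,\prod_i h_iJ_ih_i^{-1}.
\]
The solution $\rho$ gives a $K$-point of the fiber over $1$.

A matrix that is orthogonal, under the trace form, to the image of the differential
at this point commutes with $\rho(\Gamma)$. This is seen by varying the factors of
the product one after another, from left to right. Such a matrix is scalar. The
image is therefore $\mathfrak{sl}_n$, and the morphism is smooth at our point.

By Hensel's lemma, the point lifts to a $W$-point of the fiber over $1$. The lifted
representation spans $M_n(W)$, by Burnside's theorem and Nakayama's lemma. It is
thus a solution in characteristic zero, and Proposition~\ref{necessary} applies.
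\end{proof}

\begin{cor*}
The solvability of the Deligne--Simpson problem depends only on the sizes of the
Jordan blocks for each eigenvalue and on the multiplicative relations among the
eigenvalues. It does not otherwise depend on the algebraically closed field or on
its characteristic.
\end{cor*}

\section*{Appendix: Admissible classes in positive genus}

\begin{prop}
Let $g\ge1$, and let $C_1,\dots,C_r\subset\GL_n(K)$ satisfy $\xi^{[\alpha]}=1$,
that is, $\prod_i\det C_i=1$. The classes are admissible unless $g=1$ and one of
the following holds:
\begin{enumerate}
\item[(a)] all $C_i$ are scalar, and the product of the scalars has order less than
$n$;
\item[(b)] one class consists of scalar multiples of transvections, the others are
scalar, and the product of all the scalars is $1$.
\end{enumerate}
In these two cases there is no solution. Consequently, the existence of a solution
implies admissibility.
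\label{positive}
\end{prop}

\begin{proof}
Let $g=1$, and put $A=\rho(a_1)$ and $B=\rho(b_1)$ for a solution $\rho$. In case
(a), $[A,B]$ is a scalar of order $d<n$. Then $A^d$ and $B^d$ are scalar, and
$\rho(\Gamma)$ spans an algebra of dimension at most $d^2<n^2$. In case (b),
$AB-BA$ has rank one, so $A$ and $B$ are simultaneously triangularizable
\cite{Gur}. Both conclusions contradict irreducibility.

We turn to the first assertion. The vector $\alpha$ is a root by
Subsection~\ref{roots}. Consider a decomposition of $\alpha$ that violates
\eqref{ineq}. Let $\beta^1,\dots,\beta^s$ be its strict terms, let $\alpha'$ be
their sum, and let $\theta=\alpha-\alpha'$ be the sum of the remaining terms.

Each remaining term is an interval on a leg, with $\xi_{ij}=\xi_{il}$ for its
indices $j<l$. Its pairing with $\alpha$ is $m_{il}(\alpha)-m_{ij}(\alpha)$, which
is at most zero by the description of these numbers through Jordan blocks. The form
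is positive definite on the legs. Hence
\begin{equation}
\delta(\alpha')=\delta(\alpha)+(\alpha,\theta)-\tfrac12(\theta,\theta)
<\delta(\alpha)\qquad\text{if }\theta\ne0 .
\label{legs}
\end{equation}
Moreover,
\begin{equation}
\delta(\alpha')-\sum_t\delta(\beta^t)=1-s-\sum_{t<u}(\beta^t,\beta^u).
\label{difference}
\end{equation}
If $g\ge2$, then $-(\beta^t,\beta^u)\ge2$ by \eqref{form}, so \eqref{difference} is
at least $(s-1)^2$. Since $s\ge2$ or $\theta\ne0$, inequality \eqref{ineq} holds.
Thus $g=1$.

Call a strict vector \emph{scalar} if, for each $i$, only one $m_{ij}$ is nonzero.
For strict $\beta$ and $\beta'$ we now have
\begin{equation}
-(\beta,\beta')=\sum_i\sum_{j\ne l}m_{ij}(\beta)\,m_{il}(\beta')\ge0,
\label{pairing}
\end{equation}
with equality exactly when $\beta+\beta'$ is scalar.

Suppose that $\alpha'$ is not scalar. Join $t$ and $u$ by $-(\beta^t,\beta^u)$
edges. By \eqref{pairing}, this graph is connected, so \eqref{difference} is
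nonnegative. Since \eqref{ineq} fails, we have $\theta=0$ and $s\ge2$, and the
graph is a tree. Removing a leaf gives $\alpha=\beta+\beta'$ with
$(\beta,\beta')=-1$ and $\xi^{[\beta]}=\xi^{[\beta']}=1$.

The sum \eqref{pairing} then has a single nonzero term
$m_{ij}(\beta)\,m_{il}(\beta')=1$. So all classes other than $C_i$ are scalar.
After exchanging $\beta$ and $\beta'$ if necessary, we have $\beta'_0=1$, and the
nonzero multiplicities of $\alpha$ on the $i$-th leg are $m_{ij}=1$ and
$m_{il}=n-1$. From $1=\xi^{[\alpha]}=(\xi^{[\beta']})^n\,\xi_{ij}/\xi_{il}$ we get
$\xi_{ij}=\xi_{il}$. This is case (b).

Suppose that $\alpha'$ is scalar. Then $\sum_t\delta(\beta^t)=s\le n$. Adding
$\theta$ does not change the total multiplicity of any eigenvalue, so each $C_i$
has a single eigenvalue. If $\zeta$ is the product of these eigenvalues, then
$\zeta^{\beta^t_0}=1$ for all $t$. If $\theta=0$, then $s\ge2$, and we are in case
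(a). If $\theta\ne0$, then $\alpha$ is not scalar by \eqref{legs}, and
\[
\delta(\alpha)=1+\sum_i\sum_{j<l}m_{ij}(\alpha)\,m_{il}(\alpha)\ge n\ge s .
\]
Both inequalities must be equalities. The first means that exactly one class is not
scalar, and that its multiplicities are $n-1$ and $1$. The second gives $\zeta=1$.
This is again case (b).
\end{proof}

\end{document}
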